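\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,mathtools}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{xcolor}
\usepackage[colorlinks=true,linkcolor=blue!45!black,citecolor=blue!45!black,urlcolor=blue!45!black]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\A}{\mathcal A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bG}{\mathbb G}
\newcommand{\bH}{\mathbb H}
\newcommand{\bT}{\mathbb T}
\newcommand{\cc}{\mathfrak c}
\newcommand{\RO}{\operatorname{RO}}
\newcommand{\St}{\operatorname{St}}
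\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\eps}{\varepsilon}
\title[An injective space not isomorphic to its square]{An injective Banach space that is not isomorphic to its square}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We construct in ZFC an extremally disconnected compact space $K$ such that the $1$-injective Banach space $X=C(K)$ contains no isomorphic copy of $X\oplus X$. This gives a negative answer to the question whether every infinite-dimensional injective Banach space is isomorphic to its square. The density of $X$ is the continuum $\cc$, which is the least possible value, and there are $2^{\cc}$ such spaces, none of which embeds in another. The obstruction is algebraic: if the kernels of two operators on $X$ have no diagonal part, then neither has the kernel of their product. Hence the diagonal is a homomorphism of $\B(X)$ onto $C(K)$. The proofs use positive majorants of kernels, an independent family of localization orders, and a complete Boolean algebra in which every nonzero element carries its own member of that family. A second independent family shows that every Banach space embeds isometrically in a $1$-injective space that is not isomorphic to its square.
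\end{abstract}
\maketitle

\section{Introduction and main results}

A Banach space $X$ is \emph{injective} if every operator into $X$ extends to every superspace of its domain. It is \emph{$1$-injective} if an extension of the same norm always exists. By the theorem of Goodner, Nachbin, Kelley and Hasumi, the $1$-injective spaces are, up to isometry, the spaces $C(K)$ with $K$ compact and extremally disconnected; see \cite[Chapter~1]{ACCGM}. The standard infinite-dimensional examples, such as $\ell^\infty(\Gamma)$ and $L^\infty[0,1]$, are isomorphic to their squares, and so is every infinite-dimensional injective bidual space, by a theorem of Haydon \cite{Haydon}. This property is what makes Pe\l czy\'nski's decomposition method available for them. Whether every infinite-dimensional injective space has it is one of the basic open questions about this class; see the monograph of Avil\'es, Cabello S\'anchez, Castillo, Gonz\'alez and Moreno \cite{ACCGM}. We show that the answer is negative, already for $1$-injective spaces.

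Scalars may be real or complex, $\N=\{1,2,\dots\}$, and $\cc=2^{\aleph_0}$. We work in ZFC. A \emph{Stonean} space is a nonempty extremally disconnected compact Hausdorff space. An \emph{embedding} of Banach spaces is an operator that is bounded below, and $\B(X)$ is the algebra of bounded operators on $X$.

\begin{theorem}\label{thm:square}
There is a Stonean space $K$ such that $X=C(K)$ has density $\cc$ and, for $m,n\in\N$,
\begin{equation}\label{eq:powers}
 X^m\text{ embeds in }X^n\quad\Longleftrightarrow\quad m\leq n.
\end{equation}
In particular, the $1$-injective space $X$ is not isomorphic to $X\oplus X$.
\end{theorem}

Every infinite-dimensional injective space contains $\ell^\infty$ \cite{Rosenthal}, so the density cannot be lowered.

Theorem~\ref{thm:square} comes from a statement about products of operators. The \emph{kernel} of $T\in\B(C(K))$ is the family of Radon measures $\mu_x^T=T^*\delta_x$, so that
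\[
 Tf(x)=\int_K f\,d\mu^T_x\qquad(x\in K).
\]
When $K$ is Stonean, the function $x\mapsto\mu_x^T(\{x\})$ agrees off a meager set with a unique continuous function $\Theta(T)$, the \emph{diagonal} of $T$; see Proposition~\ref{prop:diagonal}. We write $M_f$ for multiplication by $f\in C(K)$. For a clopen set $a$, we put $M_a=M_{1_a}$ and identify $C(a)$ with the range of $M_a$.

\begin{theorem}\label{thm:diagonal}
There is a Stonean space $K$ satisfying the countable chain condition such that $X=C(K)$ has density $\cc$ and
\begin{equation}\label{eq:multiplicative}
 \Theta(ST)=\Theta(S)\Theta(T)\qquad(S,T\in\B(X)).
\end{equation}
The closed ideal $\I=\ker\Theta$ consists of the operators that are not bounded below on $C(a)$ for any nonempty clopen set $a$, and
\begin{equation}\label{eq:distance}
 \dist(T,\I)=\|\Theta(T)\|\qquad(T\in\B(X)).
\end{equation}
Thus $\B(X)/\I$ is isometrically isomorphic to the algebra $C(K)$. Moreover, there are $2^{\cc}$ spaces $X$ with these properties, none of which embeds in another.
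\end{theorem}

The space in Theorem~\ref{thm:square} can be any of these spaces. The number $2^{\cc}$ is the largest possible, since a Banach space of density $\cc$ is a quotient of $\ell^1(\cc)$, a space of cardinality $\cc$. The commutative quotient also excludes every other representation of $X$ as a power.

\begin{corollary}\label{cor:roots}
Let $X$ be as in Theorem~\ref{thm:diagonal}. Then $X$ is not isomorphic to $Y^n$ for any Banach space $Y$ and any $n\geq2$. If the scalars are real, $X$ admits no complex structure.
\end{corollary}
\begin{proof}
An isomorphism with $Y^n$ would give matrix units $(E_{ij})_{i,j\leq n}$ in $\B(X)$ with $\sum_iE_{ii}=\Id$. For $i\ne j$ we have $E_{ij}^2=0$, hence $\Theta(E_{ij})=0$. Then $\Theta(E_{ii})=\Theta(E_{ij})\Theta(E_{ji})=0$ for every $i$, contradicting $\Theta(\Id)=1$. In the real case, an operator with $T^2=-\Id$ would give a real function with $\Theta(T)^2=-1$.
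\end{proof}

The idea of considering products of kernels comes from Nasseri's work on the Dunford--Pettis ideal of $\B(L^1(0,1))$ \cite{Nasseri}. He represents operators by kernels, reduces to positive operators, and shows that the product of two atomless kernels, after translation averaging, leaves no mass on a strongly independent subset of the circle. Restriction to that set is then a contraction which kills products and computes distances exactly. Here the diagonal of $K\times K$ plays a similar role. There is no group to average over, and the vanishing on products comes from a rigidity built into $K$ itself. No theorem of \cite{Nasseri} is used in the proofs.

The first spaces not isomorphic to their squares were found by Bessaga and Pe\l czy\'nski \cite{BP} and by Semadeni \cite{Semadeni}. Semadeni's example is $C[0,\omega_1]$, and Loy and Willis \cite{LW} found a character on its algebra of operators. Koszmider's spaces $C(K)$ with few operators \cite{Koszmider04} are not even isomorphic to their hyperplanes. These are the closest earlier examples we know, and none of them contains $\ell^\infty$. An infinite-dimensional injective space contains a complemented copy of $\ell^\infty$ and is isomorphic to its hyperplanes. Accordingly, our ideal $\I$ is much larger than the ideal of weakly compact operators.

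The Boolean-algebraic methods also have predecessors. Attaching a different invariant to each part of an algebra is the classical route to rigid complete Boolean algebras, as in the work of McAloon \cite{McAloon} and Shelah \cite{Shelah}. Boolean rigidity alone is not enough here. There are infinite separable Stonean spaces with no nontrivial homeomorphisms \cite{DGS}, and their spaces of continuous functions are isomorphic to $\ell^\infty$ by Lindenstrauss's theorem \cite{Lindenstrauss}. We need invariants that survive passage through an arbitrary positive kernel. Our partial orders are bounded versions of the localization order \cite{BJ}, related to Bell's algebras \cite{Bell}. We separate them by rapidly growing parameters, a device used by Goldstern and Shelah \cite{GS}, and we test them with Kelley's intersection numbers \cite{Kelley}.

Section~\ref{sec:kernels} constructs the diagonal. Sections~\ref{sec:independent} and~\ref{sec:rigid} build the space $K$, and Section~\ref{sec:products} proves both main theorems. Section~\ref{sec:large} gives examples containing any prescribed Banach space. Nothing in the earlier sections depends on it.

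\section{Kernels and their diagonals}\label{sec:kernels}

We use two classical facts about a Stonean space $K$. First, every bounded continuous function on a dense subset of $K$ extends continuously to $K$ \cite[6M]{GJ}. Second, real $C(K)$ is Dedekind complete and has an order unit, so every bounded operator from a real space $C(L)$ into it has a modulus, by the Riesz--Kantorovich theorem \cite[Section~1.3]{MN}. Consequently, every operator $T:C(L)\to C(K)$ has a \emph{positive majorant}, that is, a positive operator $U$ with
\begin{equation}\label{eq:majorant}
 |Tf|\leq U|f|\qquad(f\in C(L)).
\end{equation}
In the complex case, write $T=T_1+iT_2$ with $T_1,T_2$ real and take $U=2(|T_1|+|T_2|)$. In terms of kernels, \eqref{eq:majorant} says that $|\mu_x^T|\leq\mu_x^U$.

For the rest of this section, $K$ is an arbitrary Stonean space and $X=C(K)$. The map $T\mapsto M_{\Theta(T)}$ is the classical band projection onto the center; see Schep \cite{Schep} and Voigt \cite{Voigt}. We include proofs of the local estimates that we need.

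\begin{lemma}\label{lem:local}
Let $T\in\B(X)$ and $\eps>0$. Every nonempty clopen set $a$ contains a nonempty clopen set $b$ such that
\begin{equation}\label{eq:local}
 |\mu_x^T|(b\setminus\{x\})\leq\eps\qquad(x\in b).
\end{equation}
\end{lemma}
\begin{proof}
Let $U$ be a positive majorant of $T$. Let $t$ be the infimum of $\|1_bU1_b\|$ over nonempty clopen sets $b\subseteq a$, and choose such a set with $\|1_bU1_b\|<t+\eps$.

Fix a clopen set $c\subseteq b$. Every nonempty clopen $d\subseteq c$ contains a point $y$ with $U1_d(y)\geq t$. At this point,
\[
 U1_{b\setminus c}(y)\leq U1_b(y)-U1_d(y)<\eps.
\]
Such points are dense in $c$, so $U1_{b\setminus c}\leq\eps$ on $c$. Thus $\mu_x^U(b\setminus c)\leq\eps$ whenever $c\subseteq b$ is a clopen neighborhood of $x$. Every compact subset of $b\setminus\{x\}$ misses such a neighborhood. Inner regularity now gives \eqref{eq:local}.
\end{proof}

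\begin{proposition}\label{prop:diagonal}
For $T\in\B(X)$ there is a unique $\Theta(T)\in C(K)$ that agrees with $x\mapsto\mu_x^T(\{x\})$ off a meager set. The map $\Theta:\B(X)\to C(K)$ is a linear contraction, and
\begin{equation}\label{eq:module}
 \Theta(\Id)=1,\qquad \Theta(M_fTM_g)=f\,\Theta(T)\,g\qquad(f,g\in C(K)).
\end{equation}
If $\Theta(T)=0$ and $\eps>0$, then every nonempty clopen set contains a nonempty clopen set $b$ with
\begin{equation}\label{eq:corner}
 \|M_bTM_b\|\leq\eps.
\end{equation}
\end{proposition}
\begin{proof}
Put $h(x)=\mu_x^T(\{x\})$, so that $|h|\leq\|T\|$. Let $O_n$ be the union of all clopen sets satisfying \eqref{eq:local} with $\eps=1/n$. It is open and dense by Lemma~\ref{lem:local}, so $O=\bigcap_nO_n$ is dense by Baire's theorem. On each clopen set $b$ used to define $O_n$, the function $h$ is within $1/n$ of the continuous function $T1_b$. Hence the restriction of $h$ to $O$ is continuous, and it extends to a function $\Theta(T)\in C(K)$ of norm at most $\|T\|$.

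Two continuous functions that agree off a meager set are equal. This gives uniqueness. It also gives linearity and \eqref{eq:module}, since the corresponding identities for the atoms $\mu_x^T(\{x\})$ hold at every point.

Suppose that $\Theta(T)=0$, and choose $b$ as in Lemma~\ref{lem:local}. For a dense set of $x\in b$ we have $\mu_x^T(\{x\})=0$, and therefore $|\mu_x^T|(b)\leq\eps$. It follows that $|T(1_bf)|\leq\eps\|f\|$ on a dense subset of $b$, hence on all of $b$. This is \eqref{eq:corner}.
\end{proof}

In general $\Theta$ is not multiplicative. An operator that interchanges two homeomorphic halves of $K$ has zero diagonal, while its square is the identity. The next two sections produce a space on which mass cannot leave the diagonal and return in this way, even through a diffuse kernel.

\section{An independent family of partial orders}\label{sec:independent}

We identify a Boolean algebra $\bH$ with the algebra of clopen subsets of its Stone space $\St(\bH)$. This space is Stonean exactly when $\bH$ is complete. A \emph{complete subalgebra} of a complete Boolean algebra is a subalgebra closed under arbitrary joins.

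All partial orders have a largest element. Their elements are called conditions, and $q\leq p$ is read as ``$q$ extends $p$''. Write $\RO(P)$ for the Boolean completion of $P$, and $[p]$ for the image of a condition $p$. The following facts are standard; see \cite[Chapters~7, 14 and~15]{Jech}.
\begin{enumerate}
\item[(B1)] The elements $[p]$ are nonzero, and every nonzero element of $\RO(P)$ lies above one of them. Finitely many conditions have a common extension exactly when their images have nonzero meet.
\item[(B2)] Let $\theta$ be a regular uncountable cardinal. If $P$ is \emph{$\theta$-cc}, meaning that its antichains have size less than $\theta$, then every join in $\RO(P)$ is attained by a subfamily of size less than $\theta$. In particular, $|\RO(P)|\leq|P|^{<\theta}$ when $P$ is infinite.
\item[(B3)] The algebras $\RO(P')$ and $\RO(P'')$ are complete subalgebras of $\RO(P'\times P'')$. A nonzero element of the first meets every nonzero element of the second.
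\end{enumerate}

\begin{definition}\label{def:dominates}
A Boolean algebra $\bH$ \emph{dominates} a Boolean algebra $\bG$ if there is a finitely additive map $\nu:\bG\to C(\St(\bH))_+$ with
\[
 \inf\{\|\nu(g)\|:g\in\bG,\ g\ne0\}>0.
\]
\end{definition}

Such a map $\nu$ extends to a positive linear map on the simple functions on $\St(\bG)$. In particular, it is monotone, and
\begin{equation}\label{eq:overlap}
 \sum_{s=1}^r1_{g_s}\leq w\quad\Longrightarrow\quad\sum_{s=1}^r\nu(g_s)\leq w\,\nu(1).
\end{equation}

\begin{definition}\label{def:independent}
Let $P_*$ and $P_\ell$, $\ell\in\Lambda$, be partial orders, and let $P$ be their finite-support product. Put $\bT=\RO(P)$ and $\bG_\ell=\RO(P_\ell)$. Let $\bH_\ell$ be the completion of the product of all factors other than $P_\ell$, including $P_*$. The family $(P_\ell)$ is \emph{independent over $P_*$} if $\bH_\ell$ does not dominate $\bG_\ell$ for any $\ell\in\Lambda$. When $P_*$ has one element, we simply call the family \emph{independent}.
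\end{definition}

Define positive integers recursively by
\begin{equation}\label{eq:parameters}
 w_n=(n!)^2,\qquad N_n=n\,w_n\,(N_1\cdots N_{n-1})^n\qquad(n\in\N),
\end{equation}
where the empty product is $1$. Put $\Omega=\prod_{n}\{1,\dots,N_n\}$. For an infinite set $A\subseteq\N$, let $P_A$ consist of the finite sets $p\subseteq\Omega$ such that
\begin{equation}\label{eq:width}
 |\{\eta(n):\eta\in p\}|\leq w_n\qquad(n\in A),
\end{equation}
ordered by reverse inclusion. Every singleton is a condition.

Let $\A$ be an almost disjoint family of infinite subsets of $\N$, so that distinct members have finite intersection. Let $P(\A)$ be the finite-support product of the orders $P_A$, $A\in\A$. We regard a condition of $P(\A)$ as a finite subset of $\A\times\Omega$ whose sections satisfy \eqref{eq:width}. For each condition we fix an enumeration
\[
 q=\{(A_1,\eta_1),\dots,(A_j,\eta_j)\},
\]
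and call $j$ its length. The sets $A_u$ need not be distinct. We say that $m\in\N$ \emph{separates} $q$ if $A_u\cap[1,m)=A_v\cap[1,m)$ implies $A_u=A_v$. All sufficiently large $m$ separate $q$.

\begin{lemma}\label{lem:union}
Let $q^s=\{(A^s_u,\eta^s_u):1\leq u\leq j\}$, $1\leq s\leq r$, be conditions of the same length, each separated by $m$. Let $n\in\N$, and assume the following.
\begin{enumerate}
\item[(a)] For each $u$, the set $A_u^s\cap[1,m)$ and the restriction of $\eta_u^s$ to $[1,n)$ do not depend on $s$.
\item[(b)] If $i\geq n$ belongs to some $A_u^s$, then $rj\leq w_i$.
\end{enumerate}
Then $q^1\cup\dots\cup q^r$ is a condition.
\end{lemma}
\begin{proof}
Fix a set $A$ that occurs in the union, and fix $i\in A$. If $i\geq n$, then \eqref{eq:width} holds at $i$ by (b), because the union has at most $rj$ elements.

Suppose that $i<n$. If $A$ occurs in $q^s$, then by separation it occurs precisely at the positions $u$ for which $A_u^s\cap[1,m)=A\cap[1,m)$. By (a), these positions are the same for all such $s$, and so are the values $\eta^s_u(i)$. The section of the union at $A$ therefore takes the same values at $i$ as the section of a single $q^s$.
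\end{proof}

\begin{proposition}\label{prop:independent}
The order $P(\A)$ satisfies the countable chain condition, and the family $(P_A)_{A\in\A}$ is independent.
\end{proposition}
\begin{proof}
For a condition of length $j$, choose a separating integer $n$ with $2j\leq w_n$. Record $j$, $n$, the sets $A_u\cap[1,n)$, and the restrictions of the $\eta_u$ to $[1,n)$. There are countably many possible records. Two conditions with the same record are compatible by Lemma~\ref{lem:union}, applied with $m=n$ and $r=2$. Hence antichains are countable.

Fix $A\in\A$, and suppose that $\bH_A=\RO(P(\A\setminus\{A\}))$ dominates $\bG_A=\RO(P_A)$. Choose an additive map $\nu$ and $\eps>0$ with $\|\nu(g)\|>\eps$ for all nonzero $g$. For $\eta\in\Omega$, put $g_\eta=[\{\eta\}]\in\bG_A$. By (B1), there is a condition $q_\eta\in P(\A\setminus\{A\})$ such that
\begin{equation}\label{eq:witness}
 \nu(g_\eta)>\eps\quad\text{on }[q_\eta].
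\end{equation}
Let $j$ be the length of $q_\eta$, and let $A_1,\dots,A_j$ be the sets occurring in its enumeration. Choose $m$ that separates $q_\eta$ and satisfies $A_u\cap A\subseteq[1,m)$ for every $u$. This is possible by almost disjointness. Classify the points $\eta$ according to
\[
 j,\qquad m,\qquad (A_u\cap[1,m))_{u\leq j}.
\]
This partitions $\Omega$ into countably many classes $\Omega_t$.

Some class takes every value in $\{1,\dots,N_n\}$ at all but finitely many coordinates $n\in A$. Otherwise we could choose distinct $n_t\in A$ and values $v_t$ omitted by $\Omega_t$ at $n_t$. A point with $\eta(n_t)=v_t$ for all $t$ would then belong to no class. Fix a class with this property, with parameters $j$ and $m$. Choose $n\in A$ at which it takes all values, so large that
\begin{equation}\label{eq:large-n}
 n\geq j,\qquad n\geq m,\qquad n\eps>\|\nu(1)\|.
\end{equation}

Take $N_n$ members of the class with distinct $n$th coordinates. For each such $\eta$, restrict the $j$ sequences occurring in $q_\eta$ to $[1,n)$. There are at most $(N_1\cdots N_{n-1})^n$ possible lists of restrictions. By \eqref{eq:parameters}, some $r=nw_n$ of the chosen points, say $\eta^1,\dots,\eta^r$, have the same list.

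The conditions $q_{\eta^1},\dots,q_{\eta^r}$ satisfy hypothesis (a) of Lemma~\ref{lem:union}. The integer $n$ belongs to none of the sets occurring in them, since $n\in A$ and $n\geq m$. For $i>n$,
\[
 rj\leq n^2w_n\leq w_{n+1}\leq w_i.
\]
Thus (b) holds as well, and the sets $[q_{\eta^s}]$ have a common point $y$.

The values $\eta^s(n)$ are distinct and $n\in A$. By \eqref{eq:width} and (B1), any $w_n+1$ of the elements $g_{\eta^s}$ have meet zero. Hence $\sum_s1_{g_{\eta^s}}\leq w_n$. Now \eqref{eq:witness} and \eqref{eq:overlap} give
\[
 nw_n\eps<\sum_{s=1}^r\nu(g_{\eta^s})(y)\leq w_n\|\nu(1)\|,
\]
contrary to \eqref{eq:large-n}.
\end{proof}

\section{An operator-rigid Stonean space}\label{sec:rigid}

\begin{definition}\label{def:rigid}
A Stonean space $K$ is \emph{operator-rigid} if, for every positive $U\in\B(C(K))$, every nonempty clopen set $a$ and every $\eps>0$, there is a nonempty clopen set $b\subseteq a$ with
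\[
 U1_b\leq\eps\quad\text{on }K\setminus a.
\]
\end{definition}

The product algebra $\bT$ of an independent family is not the space we want, since each factor is present below every nonzero element. We pass to a subalgebra in which each factor is present only below one assigned element, and every nonzero element is assigned a factor.

\begin{proposition}\label{prop:rigid}
Use the notation of Definition~\ref{def:independent}. Suppose that $(P_\ell)_{\ell\in\Lambda}$ is independent over $P_*$, that $P$ is $\theta$-cc for a regular uncountable cardinal $\theta$, and that
\[
 \max\{\theta,|\bT|\}\leq|\Lambda|.
\]
Then there are a complete subalgebra $\bB$ of $\bT$ containing $\RO(P_*)$, and nonzero elements $z_\ell\in\bB\cap\bH_\ell$, $\ell\in\Lambda$, with the following properties.
\begin{enumerate}
\item[(i)] If $g\in\bG_\ell$ is nonzero, then $z_\ell\wedge g$ is a nonzero element of $\bB$.
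\item[(ii)] Every nonzero element of $\bB$ equals $z_\ell$ for some $\ell$.
\item[(iii)] If $b\in\bB$ and $\ell\in\Lambda$, then $b\wedge\neg z_\ell\in\bH_\ell$.
\end{enumerate}
The space $\St(\bB)$ is infinite and operator-rigid.
\end{proposition}
\begin{proof}
Partition $\Lambda$ into sets $\Lambda_\xi$, $\xi<\theta$, each of cardinality $|\Lambda|$. We define an increasing chain $(\bB_\xi)_{\xi<\theta}$ of complete subalgebras of $\bT$, starting with $\bB_0=\RO(P_*)$. Given $\bB_\xi$, choose a surjection
\[
 \Lambda_\xi\longrightarrow\bB_\xi\setminus\{0\},\qquad \ell\longmapsto z_\ell.
\]
Let $\bB_{\xi+1}$ be the complete subalgebra generated by $\bB_\xi$ and the elements
\[
 z_\ell\wedge g\qquad(\ell\in\Lambda_\xi,\ g\in\bG_\ell).
\]
At a limit stage, take the complete subalgebra generated by the preceding ones. Finally, put $\bB=\bigcup_{\xi<\theta}\bB_\xi$. By (B2) and the regularity of $\theta$, this union is a complete subalgebra.

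By induction, $\bB_\xi$ lies in the completion of the product of $P_*$ and the factors indexed by $\bigcup_{\zeta<\xi}\Lambda_\zeta$. Hence $z_\ell\in\bH_\ell$ for every $\ell$. Property (i) follows from the construction and (B3), and (ii) follows from the choice of the surjections.

For (iii), fix $\ell$ and consider
\[
 \mathbb D=\{t\in\bT:t\wedge\neg z_\ell\in\bH_\ell\}.
\]
Since $z_\ell\in\bH_\ell$, this is a complete subalgebra of $\bT$. It contains $\bH_\ell$ and every element below $z_\ell$. We show by induction that $\bB_\xi\subseteq\mathbb D$. The initial and limit stages are immediate. Suppose that $\bB_\xi\subseteq\mathbb D$, and let $k\in\Lambda_\xi$ and $g\in\bG_k$. If $k=\ell$, then $z_k\wedge g\leq z_\ell$. If $k\ne\ell$, then $z_k\in\bB_\xi\subseteq\mathbb D$ and $g\in\bH_\ell\subseteq\mathbb D$. In both cases $z_k\wedge g\in\mathbb D$. Thus $\bB_{\xi+1}\subseteq\mathbb D$, which proves (iii).

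A finite algebra is dominated by every nontrivial algebra: let $\nu(g)$ be the constant function equal to the number of atoms below $g$. Therefore each $\bG_\ell$ is infinite. The map $g\mapsto z_\ell\wedge g$ is injective by (i), so $\bB$ is infinite.

Put $K=\St(\bB)$, and let $U$, $a$ and $\eps$ be as in Definition~\ref{def:rigid}. By (ii), $a=z_\ell$ for some $\ell$. By (iii), every clopen subset of $K\setminus a$ is an element of $\bH_\ell$. Matching the indicator functions of these elements in the two Stone spaces gives a positive linear isometry
\[
 J:C(K\setminus a)\longrightarrow C(\St(\bH_\ell)).
\]
The formula
\[
 \nu(g)=J\bigl(1_{K\setminus a}\,U1_{a\wedge g}\bigr)\qquad(g\in\bG_\ell)
\]
defines a finitely additive map into $C(\St(\bH_\ell))_+$. Independence provides a nonzero $g$ with $\|\nu(g)\|\leq\eps$. The clopen set $b=a\wedge g$ is nonempty by (i), and $U1_b\leq\eps$ on $K\setminus a$.
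\end{proof}

\begin{corollary}\label{cor:existence}
For every almost disjoint family $\A$ of cardinality $\cc$, the algebra $\RO(P(\A))$ has a complete subalgebra $\bB_\A$ as in Proposition~\ref{prop:rigid}. The space $K_\A=\St(\bB_\A)$ is operator-rigid and satisfies the countable chain condition, and $C(K_\A)$ has density $\cc$.
\end{corollary}
\begin{proof}
The order $P(\A)$ has cardinality $\cc$. By Proposition~\ref{prop:independent} and (B2), its completion has cardinality at most $\cc^{\aleph_0}=\cc$. Apply Proposition~\ref{prop:rigid} with $\theta=\omega_1$, $\Lambda=\A$ and trivial $P_*$. The countable chain condition passes to subalgebras. Since $\bB_\A$ is infinite and complete, it has at least $\cc$ elements, and hence exactly $\cc$. The indicators of these elements are $1$-separated and span a dense subspace of $C(K_\A)$.
\end{proof}

\section{Products of kernels and the square problem}\label{sec:products}

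The next proposition plays the role of the annihilation of products in \cite{Nasseri}. The diagonal estimate controls an operator inside a small clopen set, and operator rigidity controls it outside.

\begin{proposition}\label{prop:annihilation}
Let $K$ be operator-rigid, let $X=C(K)$, and suppose that $T\in\B(X)$ satisfies $\Theta(T)=0$. For every $\eps>0$, every nonempty clopen set contains a nonempty clopen set $b$ with
\begin{equation}\label{eq:column}
 \|TM_b\|\leq\eps.
\end{equation}
Consequently, $\Theta(ST)=0$ for every $S\in\B(X)$.
\end{proposition}
\begin{proof}
Inside the given clopen set, Proposition~\ref{prop:diagonal} provides a nonempty clopen set $a$ with $\|M_aTM_a\|\leq\eps$. Let $U$ be a positive majorant of $T$. Choose a nonempty clopen set $b\subseteq a$ with $U1_b\leq\eps$ on $K\setminus a$. If $\|f\|\leq1$, then $|T(1_bf)|\leq\eps$ on $a$ by the choice of $a$, and
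\[
 |T(1_bf)|\leq U1_b\leq\eps\quad\text{on }K\setminus a.
\]
This proves \eqref{eq:column}.

For any such $b$, equation~\eqref{eq:module} and contractivity give
\[
 \|1_b\,\Theta(ST)\|=\|\Theta(STM_b)\|\leq\eps\|S\|.
\]
The union of these sets $b$ is dense, so $\|\Theta(ST)\|\leq\eps\|S\|$. Let $\eps$ tend to zero.
\end{proof}

\begin{proposition}\label{prop:homomorphism}
If $K$ is operator-rigid and $X=C(K)$, then \eqref{eq:multiplicative} and \eqref{eq:distance} hold. An operator belongs to $\I=\ker\Theta$ if and only if it is not bounded below on $C(a)$ for any nonempty clopen set $a$.
\end{proposition}
\begin{proof}
For $T\in\B(X)$, put $T_0=T-M_{\Theta(T)}$. By \eqref{eq:module}, $\Theta(T_0)=0$. Proposition~\ref{prop:annihilation} gives
\[
 \Theta(ST)=\Theta(SM_{\Theta(T)})+\Theta(ST_0)=\Theta(S)\Theta(T).
\]
Hence $\I$ is a closed two-sided ideal. If $W\in\I$, then
\[
 \|T-W\|\geq\|\Theta(T-W)\|=\|\Theta(T)\|,
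\]
with equality for $W=T_0$. This proves \eqref{eq:distance}.

If $T\in\I$, then \eqref{eq:column} shows that $T$ is not bounded below on any $C(a)$. If $T\notin\I$, choose $\eps>0$ and a nonempty clopen set on which $|\Theta(T)|\geq2\eps$. By Proposition~\ref{prop:diagonal}, it contains a nonempty clopen set $b$ with $\|M_bT_0M_b\|\leq\eps$. For $f\in C(b)$,
\[
 \|Tf\|\geq\|M_bTf\|\geq\|\Theta(T)f\|-\|M_bT_0f\|\geq\eps\|f\|.
\]
So $T$ is bounded below on $C(b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diagonal}]
Fix an almost disjoint family $\A$ of cardinality $\cc$. Corollary~\ref{cor:existence} and Proposition~\ref{prop:homomorphism} show that $K_\A$ has the stated properties. The map $\Theta$ is onto because $\Theta(M_f)=f$. It remains to produce $2^{\cc}$ incomparable examples.

Split $\A$ into $\cc$ pairs. Choosing one member from each pair gives $2^{\cc}$ subfamilies of cardinality $\cc$, none contained in another. Let $\A'$ and $\A''$ be two distinct ones, and choose $A\in\A'\setminus\A''$. Let
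\[
 T:C(K_{\A'})\longrightarrow C(K_{\A''})
\]
be an operator with positive majorant $U$, and let $z_A\in\bB_{\A'}$ be the element assigned to $A$ in Proposition~\ref{prop:rigid}.

Since $\bB_{\A''}$ is a subalgebra of $\bH=\RO(P(\A''))$, we may regard $C(K_{\A''})$ as a closed sublattice of $C(\St(\bH))$. By Proposition~\ref{prop:independent}, applied to $\A''\cup\{A\}$, the algebra $\bH$ does not dominate $\RO(P_A)$. Apply this to the additive map $g\mapsto U1_{z_A\wedge g}$. We obtain nonzero elements $g$ for which
\[
 \|T1_{z_A\wedge g}\|\leq\|U1_{z_A\wedge g}\|
\]
is arbitrarily small. Each function $1_{z_A\wedge g}$ has norm one, by Proposition~\ref{prop:rigid}(i). Thus $T$ is not an embedding.
\end{proof}

Multiplicativity of the diagonal turns embedding questions into comparisons of ranks of scalar matrices.

\begin{proposition}\label{prop:multiplicity}
Let $K$ be operator-rigid, and let $a_1,\dots,a_m$ and $b_1,\dots,b_n$ be clopen subsets of $K$. Then $Y=\bigoplus_{i=1}^mC(a_i)$ embeds in $Z=\bigoplus_{j=1}^nC(b_j)$ if and only if
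\begin{equation}\label{eq:multiplicity}
 \sum_{i=1}^m1_{a_i}\leq\sum_{j=1}^n1_{b_j}.
\end{equation}
\end{proposition}
\begin{proof}
Suppose that \eqref{eq:multiplicity} holds. Decompose both spaces over the atoms of the finite algebra generated by the given sets. For each atom $c$, the summand $C(c)$ occurs in $Z$ at least as often as in $Y$. Hence $Y$ embeds in $Z$.

Conversely, let $T:Y\to Z$ be an embedding. The space $Y$ is injective, so there is $S:Z\to Y$ with $ST=\Id_Y$. Write $T=(T_{ji})$ and $S=(S_{ij})$ as matrices of operators on $C(K)$, with $T_{ji}=M_{b_j}T_{ji}M_{a_i}$ and $S_{ij}=M_{a_i}S_{ij}M_{b_j}$. Then
\[
 \sum_{j=1}^nS_{ij}T_{jk}=\delta_{ik}M_{a_i}\qquad(1\leq i,k\leq m).
\]
Fix $x\in K$, and form the scalar matrices $s=(\Theta(S_{ij})(x))$ and $t=(\Theta(T_{ji})(x))$. By Proposition~\ref{prop:homomorphism}, $st$ is the diagonal matrix with entries $1_{a_i}(x)$. By \eqref{eq:module}, the $j$th row of $t$ vanishes unless $x\in b_j$. Therefore
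\[
 \sum_i1_{a_i}(x)=\operatorname{rank}(st)\leq\operatorname{rank}(t)\leq\sum_j1_{b_j}(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:square}]
Take $K$ from Corollary~\ref{cor:existence}, and apply Proposition~\ref{prop:multiplicity} with all the sets $a_i$ and $b_j$ equal to $K$.
\end{proof}

\begin{remark}
Proposition~\ref{prop:multiplicity} also shows that $C(a)$ embeds in $C(b)$ only when $a\subseteq b$, and that no nonzero summand $C(a)$ is isomorphic to its square. Each point $x\in K$ gives a character $T\mapsto\Theta(T)(x)$ of $\B(X)$. In particular, $X$ fails the SHAI property studied in \cite{JPS}: a character is a surjective, noninjective homomorphism onto the algebra of operators on a one-dimensional space.
\end{remark}

\section{Spaces of large density}\label{sec:large}

Large examples cannot be obtained by adding a large summand to $X$. Indeed, $X\oplus\ell^\infty(\Gamma)$ is isomorphic to $\ell^\infty(\Gamma)$ once $\Gamma$ is large enough. We use instead a second independent family, indexed by disjoint stationary sets. The idea of running a ladder through pairs of indistinguishable coordinates comes from Shelah's unembeddability arguments \cite{Shelah}.

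\begin{theorem}\label{thm:large}
Every Banach space embeds isometrically in $C(K)$ for some operator-rigid Stonean space $K$. The $1$-injective space $X=C(K)$ satisfies \eqref{eq:powers}, \eqref{eq:multiplicative} and \eqref{eq:distance}.
\end{theorem}

Fix an infinite set $\Gamma$. Let $P_*$ be the family of its nonempty subsets, ordered by inclusion, so that $\RO(P_*)$ is the power set of $\Gamma$. Put
\[
 \lambda=2^{|\Gamma|},\qquad \tau=2^\lambda,\qquad \kappa=\tau^+.
\]
Then $\lambda^{\aleph_0}=\lambda$, $\tau^\lambda=\tau$ and $\kappa^\lambda=\kappa$. By Solovay's splitting theorem \cite[Chapter~8]{Jech}, there are pairwise disjoint stationary sets $S_\ell\subseteq\kappa$, $\ell<\kappa$, consisting of ordinals of countable cofinality.

An \emph{$\ell$-ladder} is a subset of $S_\ell$ of order type $\omega$ whose supremum belongs to $S_\ell$. Let $P_\ell$ consist of the partial functions from $S_\ell$ to $\{0,1\}$ whose domains are covered by finitely many $\ell$-ladders and singletons, ordered by reverse inclusion.

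A condition in the finite-support product $P$ of $P_*$ and the $P_\ell$ can be written as $(G,q)$. Here $\emptyset\ne G\subseteq\Gamma$, and $q$ is a partial function on $\kappa$ with countable domain. Two conditions are compatible exactly when their first coordinates meet and their functions agree on the common domain.

\begin{lemma}\label{lem:stationary}
The order $P$ is $\lambda^+$-cc and has cardinality $\kappa$. The family $(P_\ell)_{\ell<\kappa}$ is independent over $P_*$.
\end{lemma}
\begin{proof}
The cardinality follows from $\kappa^{\aleph_0}=\kappa$. Since $\lambda^{\aleph_0}=\lambda$, the $\Delta$-system lemma \cite[Chapter~9]{Jech} shows that among any $\lambda^+$ conditions there are $\lambda^+$ whose domains have a common pairwise intersection. There are at most $\lambda$ choices for the first coordinate and for the values on that intersection. Hence two of the conditions are compatible.

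Fix $\ell$, and let $R$ be the product of all factors other than $P_\ell$. Thus $\bH_\ell=\RO(R)$. For $\alpha<\kappa$, let $R_\alpha$ consist of the conditions $(G,q)\in R$ with $\dom q\subseteq\alpha$. For $r=(G,q)\in R$, put $r|\alpha=(G,q|\alpha)$. A member of $R_\alpha$ is compatible with $r$ if and only if it is compatible with $r|\alpha$. We need three observations.

First, if $h$ is the join of the images of a set $I\subseteq R_\alpha$, then
\begin{equation}\label{eq:restriction}
 [r]\leq h\quad\Longrightarrow\quad[r|\alpha]\leq h.
\end{equation}
Otherwise some $r'\leq r|\alpha$ is incompatible with every member of $I$, and then so is $r'|\alpha$. But $r'|\alpha$ is compatible with $r$, and a common extension contradicts $[r]\leq h$. By (B2), every $h\in\bH_\ell$ is such a join for all sufficiently large $\alpha<\kappa$.

Second, for fixed $\alpha$ there are at most $\tau$ different sets of the form
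\[
 D_\alpha(h)=\{r\in R_\alpha:[r]\leq h\}\qquad(h\in\bH_\ell).
\]
To see this, take an antichain $I$ that is maximal in $D_\alpha(h)$, and let $h'\leq h$ be the join of its images. If $r\in D_\alpha(h)$ and $[r]\not\leq h'$, some $r'\leq r$ is incompatible with every member of $I$. Then $r'|\alpha\in D_\alpha(h)$ could be added to $I$. Hence $D_\alpha(h)=D_\alpha(h')$ is determined by $I$. As $|R_\alpha|\leq\tau$ and $|I|\leq\lambda$, there are at most $\tau^\lambda=\tau$ possibilities.

Third, if $\delta\in S_\ell$ and $r\in R$, then
\begin{equation}\label{eq:bounded}
 r|\delta\in R_\alpha\quad\text{for some }\alpha<\delta.
\end{equation}
Indeed, a $k$-ladder with $k\ne\ell$ has supremum different from $\delta$, so its intersection with $\delta$ is bounded in $\delta$.

Suppose now that $\nu:\bG_\ell\to C(\St(\bH_\ell))_+$ is additive and that
\[
 c=\inf\{\|\nu(g)\|:g\ne0\}>0.
\]
By (B1) and monotonicity, there is $p_0\in P_\ell$ with $\|\nu([p_0])\|<3c/2$. For $p\in P_\ell$, let $F(p)$ be the closure of the open set $\{\nu([p])>3c/4\}$. This is a nonzero element of $\bH_\ell$, the map $F$ is order-preserving, and $\nu([p])\geq3c/4$ on $F(p)$. For $\beta\in S_\ell$ above $\sup\dom p_0$ and $e\in\{0,1\}$, put
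\[
 p_\beta^e=p_0\cup\{(\beta,e)\},\qquad h_\beta^e=F(p_\beta^e).
\]
The conditions $p_\beta^0$ and $p_\beta^1$ are incompatible extensions of $p_0$. At a common point of $h_\beta^0$ and $h_\beta^1$ we would have $\nu([p_0])\geq3c/2$. Therefore
\begin{equation}\label{eq:disjoint}
 h_\beta^0\wedge h_\beta^1=0.
\end{equation}

For each $\alpha<\kappa$, the second observation gives ordinals $\beta(\alpha)<\gamma(\alpha)$ in $S_\ell$, above both $\alpha$ and $\sup\dom p_0$, such that
\begin{equation}\label{eq:pair}
 D_\alpha(h^1_{\beta(\alpha)})=D_\alpha(h^1_{\gamma(\alpha)}).
\end{equation}
Choose $\varphi(\alpha)<\kappa$ above $\gamma(\alpha)$ so that $h^1_{\beta(\alpha)}$ is a join of images of members of $R_{\varphi(\alpha)}$. The ordinals closed under $\varphi$ form a club, so one of them, $\delta$, lies in $S_\ell$. Choose an increasing sequence $(\alpha_n)$ with supremum $\delta$ and $\varphi(\alpha_n)\leq\alpha_{n+1}$. The ordinals $\beta(\alpha_n)$ and $\gamma(\alpha_n)$ together form an $\ell$-ladder. Hence
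\[
 p=p_0\cup\{(\beta(\alpha_n),1):n\in\N\}\cup\{(\gamma(\alpha_n),0):n\in\N\}
\]
is a condition of $P_\ell$.

Take $r\in R$ with $[r]\leq F(p)$. By \eqref{eq:bounded}, $r|\delta\in R_{\alpha_n}$ for some $n$. Write $\beta=\beta(\alpha_n)$ and $\gamma=\gamma(\alpha_n)$. Since $p$ extends $p_\beta^1$ and $p_\gamma^0$, we have
\[
 [r]\leq h_\beta^1\qquad\text{and}\qquad[r]\leq h_\gamma^0.
\]
As $\varphi(\alpha_n)<\delta$, implication~\eqref{eq:restriction} gives $[r|\delta]\leq h_\beta^1$. By \eqref{eq:pair}, it follows that $[r]\leq[r|\delta]\leq h_\gamma^1$. Thus $0\ne[r]\leq h_\gamma^0\wedge h_\gamma^1$, contradicting \eqref{eq:disjoint}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Choose an infinite set $\Gamma$ such that the given space embeds isometrically in $\ell^\infty(\Gamma)$. By Lemma~\ref{lem:stationary} and (B2), $|\RO(P)|\leq\kappa^\lambda=\kappa$. Proposition~\ref{prop:rigid} therefore applies with $\theta=\lambda^+$ and $\Lambda=\kappa$. The resulting algebra $\bB$ contains the power set of $\Gamma$ as a subalgebra. Hence $K=\St(\bB)$ is operator-rigid and $C(K)$ contains $\ell^\infty(\Gamma)$ isometrically. The remaining assertions are Propositions~\ref{prop:homomorphism} and~\ref{prop:multiplicity}.
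\end{proof}

\section{Further questions}

Our results do not settle the Schroeder--Bernstein problem for injective spaces: if two injective spaces embed in each other, must they be isomorphic? The answer is positive for the finite sums in Proposition~\ref{prop:multiplicity}, since mutual embeddability forces equality in \eqref{eq:multiplicity}. For general spaces $C(K)$, with complemented embeddings, Koszmider \cite{Koszmider12} gave a counterexample. We also do not know whether an injective space that is isomorphic to its square must be isomorphic to the $\ell^\infty$-sum of countably many copies of itself.

A second question concerns the ideal $\I$. Its elements are described in Proposition~\ref{prop:homomorphism}, but we have not determined its closed square or the closed ideals of $\B(X)$ below it. In particular, we have not shown that every character of $\B(X)$ vanishes on $\I$.

\end{document}
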